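\documentclass{amsart}

\usepackage{amssymb,amsmath}

\newcommand{\g}{\mathfrak{g}}
\newcommand{\levi}{\mathfrak{l}}
\newcommand{\q}{\mathfrak{q}}
\newcommand{\gl}{\mathfrak{gl}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\St}{\mathcal{S}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\tB}{\mathsf{B}}
\newcommand{\tC}{\mathsf{C}}
\newcommand{\tD}{\mathsf{D}}
\newcommand{\tU}{\mathsf{U}}
\newcommand{\tT}{\mathsf{T}}
\newcommand{\ep}{\varepsilon}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Hom}{Hom}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
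\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}

\numberwithin{equation}{section}
\numberwithin{table}{section}

\begin{document}

\title[Stable Nilpotent Orbital Integrals]{On Stability and Transfer of Nilpotent Orbital Integrals of Classical Groups over an Arbitrary $p$-adic Field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine all stable linear combinations of nilpotent orbital integrals on the symplectic, orthogonal and unitary Lie algebras over any $p$-adic field, including $p=2$, and we determine the geometric orbit to which each one transfers under endoscopy. The answers are those conjectured by Assem. They were previously known, by work of Waldspurger, in large residual characteristic.
\end{abstract}

\maketitle

\section{Introduction}

Let $k$ be a $p$-adic field and let $\g$ be the Lie algebra of a quasi-split reductive group over $k$. The integrals over the rational nilpotent orbits of $\g$ govern the behaviour near the identity of both orbital integrals and characters. To use them in endoscopy one must know which of their linear combinations are stable, and where the stable ones transfer. One might expect each geometric orbit to carry exactly one stable distribution, but this is false already for $\mathrm{Sp}_4$.

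In \cite{Assem}, Assem proposed the following answer for classical groups. A stable nilpotent distribution should be a sum of stable distributions, each living on a single geometric orbit. Only special orbits should occur. The rational orbits in a special orbit should fall into packets, governed by Lusztig's canonical quotient, and each packet should carry exactly one stable distribution. Finally, endoscopic transfer should act on geometric orbits by truncated induction of Springer representations.

In this paper we prove these four statements for symplectic, orthogonal and unitary groups over every $p$-adic field. The first and last are Theorem~\ref{T:transfer}, and the other two are Theorems~\ref{T:unitary} and~\ref{T:stable}. For $\mathrm{Sp}_{2n}$ the classification reads as follows. A rational orbit is given by a partition $\lambda$ together with a quadratic form $Q_j$ for each even part $j$. Give each orbit its Liouville measure. Then a linear combination of nilpotent orbital integrals is stable if and only if it involves only special partitions, and for each $\lambda$ its coefficients depend only on the square classes $\prod_{i\geq j}\det Q_i$, where $j$ runs over the even parts such that $\lambda$ has an even number of parts $\geq j$.

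The closest earlier work is Waldspurger's monograph \cite{W01}, which settles both problems, with explicit formulas, for unramified classical groups when $p$ is large. In \cite{W21} he proves a part of Assem's stability conjectures for all quasi-split adjoint simple groups, with $p$ very large. Assem had treated some families of orbits of symplectic groups, DeBacker and Kazhdan treated $G_2$ \cite{DK}, and Tsai gave evidence for ramified unitary groups \cite{Tsai}. To our knowledge our theorems are new for small $p$, and the transfer theorem is new for ramified groups even when $p$ is large.

The restriction on $p$ in \cite{W01,W21} comes from the method, which uses the Bruhat--Tits building to pass to groups over the residue field; compare \cite{DB1,DB2}. Nevins \cite{Nevins} matched the parametrization of rational orbits by the building with the one by partitions and quadratic forms. She also showed by example that the former breaks down in small residual characteristic, where the latter remains valid. When $p=2$, even the number of rational orbits of $\mathrm{Sp}_{2n}$ is not determined by the residue field.

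We therefore work only with partitions and quadratic forms, and we treat all ranks at once. By homogeneity, transfer preserves the dimension of the centralizer of a nilpotent element $e$. This does not determine the orbit. However, if we add many Jordan blocks of size $j$ to $e$, then the dimension of the new centralizer records $\dim\ker e^j$. We show that a stable distribution can be lifted to the larger group, modulo parabolically induced ones, and then homogeneity in all the larger groups does determine the orbit. The main outside input is the existence of transfer and its compatibility with the Fourier transform \cite{W97,W06,Ngo}.

The plan is the following. Section~\ref{S:prelim} fixes notation, and Section~\ref{S:endo} recalls what we need about endoscopy. In Section~\ref{S:transfer} we carry out the argument just described. Section~\ref{S:unitary} treats the stable distributions of unitary groups, and Section~\ref{S:sp} those of symplectic and orthogonal groups. In Section~\ref{S:remarks} we discuss nonstandard transfer and the questions left open.

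\section{Preliminaries}\label{S:prelim}

Let $k$ be a finite extension of $\mathbb{Q}_p$, for any prime $p$, and set $\kappa=|k^\times/k^{\times2}|$. Fix a nontrivial character $\psi$ of $k$ and give $k$ the self-dual measure. Fix a quadratic extension $K/k$ and an element $\delta\in K^\times$ of trace zero. For any quadratic extension $K'/k$, let $\omega_{K'}$ be the associated character of $k^\times$.

By a \emph{space} of rank $n$ we mean one of the following nondegenerate spaces.
\begin{itemize}
\item Type $\tB$: a quadratic space of dimension $2n+1$ and determinant $(-1)^n$.
\item Type $\tC$: a symplectic space of dimension $2n$.
\item Type $\tD$: a quadratic space of dimension $2n$ and any determinant.
\item Type $\tU$: a Hermitian space of dimension $n$ over $K$.
\end{itemize}
In type $\tU$, subspaces, dimensions and Jordan types are taken over $K$. Two spaces are \emph{companions} if they have the same type and rank and, in type $\tD$, the same determinant. A class of companions contains one or two spaces up to isometry.

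Let $G(V)$ be the full isometry group of $V$ and $\g(V)$ its Lie algebra, with the invariant form $\langle X,Y\rangle=\frac12\tr_k(XY)$. Stability and endoscopy refer to the identity component of the isometry group. We consider only $G(V)$-invariant distributions; see Remark~\ref{R:SO} for $\mathrm{SO}_{2n}$.

\subsection{Rational nilpotent orbits}\label{SS:orbits}
For each $j$ let $W_j$ be a $j$-dimensional vector space with a Jordan block, and with a fixed nondegenerate form for which the block is skew-adjoint. This form is Hermitian in type $\tU$. Otherwise it is symmetric for odd $j$ and alternating for even $j$. If $e\in\g(V)$ is nilpotent of Jordan type $\lambda$, then
$$
(V,e)\simeq\bigoplus_j W_j\otimes Q_j,
$$
where $\dim Q_j$ is the multiplicity of $j$ in $\lambda$.

In type $\tU$ each $Q_j$ is Hermitian. In the other types, call an integer \emph{good} if it is even (type $\tC$) or odd (types $\tB$, $\tD$), and \emph{bad} otherwise. Then $Q_j$ is quadratic for good $j$ and symplectic for bad $j$. The isometry classes of the $Q_j$ classify the pairs $(V,e)$, and they are arbitrary apart from the determinant condition in type $\tB$; see \cite[I.6]{W01} and \cite[Proposition 5.1]{Nevins}. The number of quadratic forms of dimension $d$ over $k$ is \cite[Chapter VI]{Lam}
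\begin{equation}\label{E:forms}
\kappa\quad(d=1),\qquad 2\kappa-1\quad(d=2),\qquad 2\kappa\quad(d\geq3).
\end{equation}

\subsection{Labels of partitions}
Write partitions as infinite sequences $\lambda_1\geq\lambda_2\geq\cdots$ ending in zeros, and refer to the indices as rows. In types $\tB$, $\tC$, $\tD$ the bad entries group, from left to right, into \emph{pairs} $\lambda_r=\lambda_{r+1}$. In types $\tB$ and $\tD$ this includes the zeros. Let $\bar\lambda$ be obtained by lowering the first entry of each pair by $1$ and raising the second by $1$. We recover $\lambda$ from $\bar\lambda$, because the pairs are the places where $\bar\lambda$ increases.

Let $\lambda^0$ be the partition of rank zero of the same type. Thus $\bar\lambda^0$ is $(1,-1,1,\dots)$, $(0,0,0,\dots)$ or $(-1,1,-1,\dots)$ in type $\tB$, $\tC$ or $\tD$. The \emph{label} of $\lambda$ is
$$
\alpha(\lambda)=\tfrac12(\bar\lambda-\bar\lambda^0)\quad\text{in types }\tB,\tC,\tD,\qquad
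\alpha(\lambda)=\lambda\quad\text{in type }\tU.
$$
It is a sequence of nonnegative integers whose sum is the rank. In types $\tB$, $\tC$, $\tD$, its odd-numbered and even-numbered entries form the bipartition of the Springer representation. In all types, addition of labels corresponds to truncated induction. We shall not use these two facts.

Let $\iota(j)$ be $\lfloor j/2\rfloor$ in type $\tC$, $\lceil j/2\rceil$ in types $\tB$ and $\tD$, and $0$ in type $\tU$. For integers $j,t\geq0$ set
\begin{gather*}
z(\lambda)=\sum_r\bigl(r\lambda_r-\iota(\lambda_r)\bigr),\qquad
A_j(\lambda)=\sum_r\min(j,\lambda_r)-\iota(j),\\
L_t(\lambda)=\sum_{r>t}\lambda_r-\iota(\lambda_{t+1}).
\end{gather*}
If $e$ has type $\lambda$, its centralizer $\g^e$ has dimension $z(\lambda)$, or $2z(\lambda)-n$ in type $\tU$ \cite[\S6.1]{CM}. Let $\lambda\cup j^{2m}$ be the result of adding $2m$ parts equal to $j$.

\begin{lemma}\label{L:comb}
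\begin{enumerate}
\item $z(\lambda\cup j^{2m})=z(\lambda)+jm(2m+1)+2mA_j(\lambda)$.
\item $L_t(\lambda)=\max_{j\geq0}(A_j(\lambda)-tj)$, and $\sum_{t\geq0}L_t(\lambda)=z(\lambda)$.
\item $L_{r-1}-L_r=\alpha_r+\alpha_{r+1}$ in types $\tB,\tC,\tD$, and $L_{r-1}-L_r=\alpha_r$ in type $\tU$.
\end{enumerate}
Hence $z$ and the $L_t$ are linear functions of the label, the same ones in types $\tB$, $\tC$ and $\tD$, and the $L_t$ determine the label.
\end{lemma}

\begin{proof}
Part (1) follows from $\sum_rr\lambda_r=\sum_{r\leq s}\min(\lambda_r,\lambda_s)$.

In passing from $j-1$ to $j$, the quantity $A_j-tj$ changes by
$$\#\{r\colon\lambda_r\geq j\}-t-(\iota(j)-\iota(j-1)).$$
This is nonnegative for $j\leq\lambda_{t+1}$ and nonpositive afterwards, and the value at $j=\lambda_{t+1}$ is $L_t$. The second formula in (2) is immediate.

For (3), we have $L_{r-1}-L_r=\lambda_r-\iota(\lambda_r)+\iota(\lambda_{r+1})$, which settles type $\tU$. In the other types we must show that this equals $\frac12(\bar\lambda_r+\bar\lambda_{r+1})$. If $(r,r+1)$ is a pair, both equal $\lambda_r$. If not, then $\bar\lambda_r$ is $\lambda_r$ rounded up to a good integer and $\bar\lambda_{r+1}$ is $\lambda_{r+1}$ rounded down to one, and the equality follows from the definition of $\iota$.
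\end{proof}

\subsection{Nilpotent distributions}
Let $\mu_e$ be the Liouville measure on the $G(V)$-orbit of a nilpotent element $e$, for the symplectic form $\Omega([X,e],[X',e])=\langle e,[X,X']\rangle$. These measures form a basis of the space $\NN(V)$ of invariant distributions with nilpotent support.

For a type $\tT$, let $\NN=\NN_\tT$ be the direct sum of the $\NN(V)$ over all spaces of that type and of all ranks, up to isometry. Write $D_V$ for the components of $D\in\NN$. Let $\NN(\lambda)$ be the span of the $\mu_e$ of Jordan type $\lambda$, and say that its elements have \emph{degree} $z(\lambda)$. A subspace of $\NN$ is \emph{graded} if it is the sum of its intersections with the $\NN(\lambda)$.

The Fourier transform $\hat D(X)=\int\psi(\langle X,\xi\rangle)\,dD(\xi)$ is a locally integrable function which is locally constant on the regular semisimple set \cite{HC}. Put
$$
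\theta_D(X)=\bigl|\det(\ad X\mid\g/\g^X)\bigr|^{1/2}\,\hat D(X).
$$
This function determines $D$, and in rank $n$ we have
\begin{equation}\label{E:homog}
\theta_{\mu_e}(s^2X)=|s|^{\dim\g^e-n}\,\theta_{\mu_e}(X),\qquad s\in k^\times.
\end{equation}
We use the same notation for centralizers of semisimple elements. For a general linear algebra we write $\mu_\nu$ and $\theta_\nu$ for the orbit with partition $\nu$, and view $\theta_\nu$ as a function of the characteristic polynomial.

\subsection{Parabolic induction}
The distribution induced from an orbit $\mathcal O$ of a Levi subalgebra is the image of the Liouville measure under the generically finite moment map $G\times_P(\mathcal O+\mathfrak n)\to\g$, and induction commutes with the Fourier transform; see \cite{Howe} and \cite[II.1.3]{MW87}. For general linear algebras this gives
\begin{equation}\label{E:gl}
\theta_{\nu_1+\nu_2}(\chi)=\sum_{\chi=\chi_1\chi_2}\theta_{\nu_1}(\chi_1)\,\theta_{\nu_2}(\chi_2),
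\end{equation}
where partitions are added row by row.

For $r\geq1$ let $y_r\colon\NN\to\NN$ send $D$ to the distribution induced from $\mu_{1^r}\otimes D$ along the stabilizer of an isotropic subspace of dimension $r$. Then
\begin{equation}\label{E:indtheta}
\theta_{y_rD}(X)=\sum_U\theta_{1^r}(X|_U)\,\theta_D(X|_{U^\perp/U}),
\end{equation}
summed over the $X$-stable isotropic subspaces $U$ of dimension $r$. If $D=\sum c(e')\mu_{e'}$ lies in $\NN(\lambda)$, then
\begin{equation}\label{E:indcoef}
y_rD=\sum_e\Bigl(\sum_{U\subset\ker e}c(e|_{U^\perp/U})\Bigr)\mu_e,
\end{equation}
where $e$ runs over the orbits of the induced Jordan type. That type is obtained by adding $2$ to each of the first $r$ rows of $\lambda$, except that if $(r,r+1)$ is a pair then each of these two rows grows by $1$ \cite[\S7.3]{CM}. So $y_r$ adds $1$ to each of the first $r$ entries of the label, or $2$ in type $\tU$.

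\section{Endoscopy for the classical Lie algebras}\label{S:endo}

This section puts known results in a form that treats all ranks together.

\subsection{Transfer factors}
For $X\in\g(V)$ of rank $n$, define a monic polynomial $P_X\in k[T]$ of degree $n$ as follows. In type $\tU$ it is the characteristic polynomial of $X/\delta$. Otherwise, the characteristic polynomial of $X$ is $P_X(T^2)$ or $TP_X(T^2)$. Call $X$ and $P=P_X$ \emph{regular} if $P$ is separable and, outside type $\tU$, $P(0)\neq0$. We evaluate the functions $\theta_D$ only at regular elements.

For each irreducible factor $\pi$ of $P$ let $k_\pi=k(t_\pi)$, with $t_\pi$ a root of $\pi$. Define a quadratic algebra $K_\pi=k_\pi[x_\pi]$ over $k_\pi$ by $x_\pi^2=t_\pi$; in type $\tU$ take instead $K_\pi=k_\pi\otimes K$ and $x_\pi=\delta t_\pi$. Let $\sgn_\pi$ be the character of $k_\pi^\times$ whose kernel is the group of norms from $K_\pi$. Call $\pi$ \emph{split} if $K_\pi$ is not a field, and call $P$ and $X$ \emph{elliptic} if there is no split factor.

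We have $V=\bigoplus_\pi K_\pi$, together with a line in type $\tB$, and $X$ acts on $K_\pi$ by $x_\pi$. The form on $K_\pi$ is
$$
\tfrac12\tr_{K_\pi/k}(c_\pi\bar uv),\qquad
\tfrac12\tr_{K_\pi/k}(c_\pi x_\pi\bar uv),\qquad\text{or}\qquad
\tr_{K_\pi/K}(c_\pi\bar uv)
$$
in the quadratic, symplectic or Hermitian case, for some $c_\pi\in k_\pi^\times$. For a monic divisor $P_2$ of $P$ set
$$
\ep(X,P_2)=\prod_{\pi\mid P_2}\ep_\pi(X),\qquad
\ep_\pi(X)=\sgn_\pi\bigl((-1)^{n-1}c_\pi P'(t_\pi)\bigr).
$$
These signs have three elementary properties.
\begin{itemize}
\item[(a)] The pairs $(V,X)$ with a given $P$ are classified up to isometry by the signs $\ep_\pi(X)$ for nonsplit $\pi$, and these signs are arbitrary.
\item[(b)] If $\pi$ is split then $\ep_\pi(X)=1$, and deleting the summand $K_\pi$ does not change the other signs. Indeed $(-1)^{\deg\pi}\pi(t_{\pi'})$ is a norm from $K_{\pi'}$.
\item[(c)] The signs do not change when $X$ is multiplied by a square.
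\end{itemize}

Put $\tT'=\tD$ if $\tT=\tC$, and $\tT'=\tT$ otherwise. Every elliptic endoscopic Lie algebra of $\g(V)$ is a quasi-split algebra $\g(V_1)\times\g(V_2)$, where $V_1$ and $V_2$ have types $\tT$ and $\tT'$ and their ranks add up to $n$. In type $\tD$ we also require $\det V=\det V_1\det V_2$. Conversely all these algebras are endoscopic. Up to a constant, and omitting the discriminant term, the transfer factor between matching elements $(X_1,X_2)$ and $X$ is $\ep(X,P_{X_2})$; see \cite[Chapter X]{W01}, \cite{W10} and \cite{Kottwitz}. These formulas hold for all $p$.

\subsection{Stable distributions and their transfer}
\begin{definition}
Let $\St=\St_\tT$ be the space of $S\in\NN_\tT$ such that $\theta_S(X)$ depends only on $P_X$, and not otherwise on $(V,X)$. Set $\St(\lambda)=\St\cap\NN(\lambda)$. For $D\in\NN$ and elliptic $P$, let $\overline D(P)$ be the average of $\theta_D$ over the classes $(V,X)$ with $P_X=P$.
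\end{definition}

The space $\St$ is the direct sum of its parts supported on the classes of companions. By \eqref{E:homog} it is also the sum of its parts of given rank and degree.

In \eqref{E:indtheta}, the subspace $U$ is a sum of halves of some split summands $K_\pi$, and $U^\perp/U$ is obtained by deleting these summands. Hence the $y_r$ commute and preserve $\St$. So $\NN$ and $\St$ are modules over $R=\mathbb C[y_1,y_2,\dots]$. Let $R_+$ be the ideal generated by the $y_r$.

\begin{proposition}\label{P:endo}
\begin{enumerate}
\item If $\g(V)$ is quasi-split, then $S\mapsto S_V$ identifies the part of $\St$ supported on the companions of $V$ with the space of stable elements of $\NN(V)$.
\item For $S_1\in\St_\tT$ and $S_2\in\St_{\tT'}$ there is an element $S_1*S_2\in\NN_\tT$ such that
\begin{equation}\label{E:product}
\theta_{S_1*S_2}(X)=\sum_{P_X=P_1P_2}\ep(X,P_2)\,\theta_{S_1}(P_1)\,\theta_{S_2}(P_2).
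\end{equation}
If each $S_i$ is supported on the companions of $V_i$ as above, then $(S_1*S_2)_V$ is the endoscopic transfer of $(S_1)_{V_1}\otimes(S_2)_{V_2}$, up to a nonzero constant.
\item The products $S_1*S_2$ span $\NN_\tT$.
\item An element $S\in\St$ satisfies $\overline S=0$ if and only if $S\in R_+\St$.
\end{enumerate}
\end{proposition}

\begin{proof}
Transfer of functions exists and commutes with the Fourier transform up to a nonzero constant. This holds for all $p$, by \cite{W97} and the fundamental lemma \cite{W06,Ngo}. In particular a distribution is stable if and only if its Fourier transform is. Transfer preserves nilpotent support. By the Weyl integration formula, it sends a normalized stable density $\theta$ to $X\mapsto\sum\Delta(X_H,X)\theta(X_H)$, summed over the stable classes $X_H$ matching $X$. Applied to companions, this gives (1). It also gives (2), since the number of such $X_H$ with a given pair of polynomials is a constant.

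For (3), fix $V$. The Shalika germ of a stable orbital integral is a stable nilpotent distribution. So if a function $f$ is killed by all transfers of stable nilpotent distributions, then the stable orbital integrals of all its transfers vanish near $0$. By Fourier inversion on each stable class, the regular orbital integrals of $f$ vanish near $0$. Shalika germs are linearly independent \cite{HC}, so all nilpotent orbital integrals kill $f$. Averaging over $G(V)$, we find that the $(S_1*S_2)_V$ span $\NN(V)$. If $V$ has a companion other than itself, then $\tT'=\tT$, and $S_2*S_1$ differs from $S_1*S_2$ by the sign $\ep(X,P_X)$. This sign is constant on each space and takes opposite values on the two companions. This proves (3).

In (4), the ``if'' part follows from \eqref{E:indtheta}. For the converse it suffices to consider a quasi-split $\g(V)$. The case of the split quadratic plane is trivial, and otherwise our notion of ellipticity is the usual one. Call a function cuspidal if its nonelliptic regular orbital integrals vanish. The Fourier transform preserves cuspidality, so $S_V$ kills cuspidal functions. Now a germ at $0$ of stable orbital integrals which vanishes off the elliptic set comes from a cuspidal function; apply the exponential map to \cite[Proposition 3.5]{Arthur} or \cite[I.4.11]{MW16}. Thus $S_V$ kills the kernel of the descent map from stable germs on $\g(V)$ to stable germs on the proper Levi subalgebras. By duality, $S_V$ is a sum of distributions induced from stable nilpotent distributions on these subalgebras. By \eqref{E:gl}, every $\mu_\nu$ is induced from a zero orbit. Averaging over $G(V)$ and using (1), we get $S\in R_+\St$.
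\end{proof}

By (b), the product $*$ is $R$-bilinear. By (c) and \eqref{E:homog}, it adds degrees as well as ranks.

\begin{proposition}\label{P:tensor}
The $R$-module $\St$ is free, and $*$ induces an isomorphism $\St_\tT\otimes_R\St_{\tT'}\to\NN_\tT$.
\end{proposition}

\begin{proof}
We first claim that if the functions $\theta_{D_b}$ are linearly independent on the elliptic set, then the elements $D_b\in\NN$ are independent over $R$. In a nontrivial relation, choose a monomial $y_{r_1}\cdots y_{r_s}$ which occurs, with $s$ minimal. Evaluate at $X''\oplus X'$, where $X'$ is elliptic and $P_{X''}$ is a product of $s$ split irreducible factors of degrees $r_i$ (or $2r_i$ in type $\tU$). In \eqref{E:indtheta} each $y_r$ uses up at least one split factor. So the other monomials contribute zero, and the chosen one contributes a positive multiple of the corresponding combination of the $\theta_{D_b}(X')$. This is a contradiction.

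Choose elements $S_b\in\St_\tT$, each of a single rank, which form a basis modulo $R_+\St_\tT$. They generate $\St_\tT$ by induction on the rank. They are independent over $R$ by the claim and Proposition~\ref{P:endo}(4). Choose $S'_{b'}\in\St_{\tT'}$ in the same way. Suppose that $\sum a_{bb'}\theta_{S_b*S'_{b'}}$ vanishes on the elliptic set. By (a) and \eqref{E:product},
$$\sum a_{bb'}\,\overline{S_b}(P_1)\,\overline{S'_{b'}}(P_2)=0$$
for all coprime elliptic $P_1,P_2$, and hence by local constancy for all elliptic $P_1,P_2$. So all $a_{bb'}$ vanish. The claim now gives injectivity, and Proposition~\ref{P:endo}(3) gives surjectivity.
\end{proof}

\section{The transfer of nilpotent orbits}\label{S:transfer}

\subsection{Descent of the Fourier transform}
Let $Y\in\g=\g(V)$ be semisimple, with centralizer $L$ in $G=G(V)$, and write $\g=\levi\oplus\q$ with $\q=[\g,Y]$. By Harish-Chandra's theory, the Fourier transform of $D\in\NN(V)$ has a local expansion at $Y$; see \cite{HC} and \cite[Chapter 4]{BP}. That is, there is a unique $L$-invariant nilpotent distribution $r_YD$ on $\levi$ such that
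$$
\theta_D(Y+Z)=\theta_{r_YD}(Z)
$$
for all small regular semisimple $Z\in\levi$. We compute its leading terms with test functions like those of \cite{MW87}.

\begin{lemma}\label{L:descent}
\begin{enumerate}
\item $\supp(r_YD)\subset\supp(D)$.
\item Let $e\in\levi$ be nilpotent. The quadratic form $h([X,e])=\frac12\langle[Y,X],[X,e]\rangle$ on $[\q,e]$ is nondegenerate, and the coefficient of the $L$-orbit of $e$ in $r_Y\mu_e$ is
$$
\gamma(h)\,\bigl|\det(\ad Y\mid\q^e)\bigr|^{1/2}\neq0,
$$
where $\gamma(h)$ is the Weil index of $\psi\circ h$ \cite{Weil}.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix a nilpotent $e\in\levi$ and a lattice $\Lambda=\Lambda_\levi\oplus\Lambda_\q$, and write $\Lambda^*$ for the dual lattice. Put $\Lambda'=\{X\in\q\colon[X,Y]\in\Lambda_\q\}$. Take $\Lambda_\q$ so small that $\psi(\frac12\langle e,[X,[X,Y]]\rangle)=1$ on $\Lambda'$. For small $s\in k^\times$, the map
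$$
(X,Z)\mapsto\zeta=\Ad(\exp X)(Y+Z)-Y
$$
is a bijection from $s\Lambda'\times s\Lambda_\levi$ to $s\Lambda$ whose Jacobian has constant absolute value. Since $e$ is orthogonal to $\q$,
$$
\langle e,\zeta\rangle=\langle e,Z\rangle+\tfrac12\langle e,[X,[X,Y]]\rangle+O(s^3).
$$
We compute the average of $\hat D(Y+\zeta)\psi(-s^{-2}\langle e,\zeta\rangle)$ over $s\Lambda$ in these coordinates, and also from the definition of $\hat D$. For small $s$ this gives
\begin{equation}\label{E:lattice}
(r_YD)\bigl(s^{-2}(e+s\Lambda_\levi^*)\bigr)
=\bigl|\det(\ad Y\mid\q)\bigr|^{1/2}\int_{s^{-2}(e+s\Lambda^*)}\psi(\langle Y,\xi\rangle)\,dD(\xi).
\end{equation}

Nilpotent orbits are stable under multiplication by squares. So for small $s$ the right side vanishes if $e\notin\supp D$, while the left side is nonzero if the orbit of $e$ is open in $\supp(r_YD)$. Such orbits are dense in that support, which proves (1).

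Now take $D=\mu_e$, and let $c$ be the coefficient in (2). Since $[\g,e]\cap\levi=[\levi,e]$, the orbit $L\cdot e$ is open in $\overline{G\cdot e}\cap\levi$. By (1) and homogeneity, the left side of \eqref{E:lattice} is $c\vol(\Lambda^*\cap[\levi,e])$ for small $s$.

The function $\langle Y,\cdot\rangle$ on $G\cdot e$ vanishes to second order at $e$. The tangent space is the $\Omega$-orthogonal sum $[\levi,e]\oplus[\q,e]$, and the quadratic term is $h$ applied to the second component. So for small $s$ the integral on the right of \eqref{E:lattice} equals
$$
\vol(\Lambda^*\cap[\levi,e])\int_{\Lambda^*\cap[\q,e]}\psi(h(v))\,dv.
$$
We have $h(v)=-\frac12\Omega(v,[Y,v])$, so $h$ is nondegenerate. When $\Lambda_\q$ is small enough, the last integral is $\gamma(h)|\det(\ad Y\mid[\q,e])|^{-1/2}$. Since $[\q,e]\simeq\q/\q^e$, this proves (2).
\end{proof}

\subsection{Removing rows}
Fix $m\geq1$. For $j\geq0$ and a space $V$, let $V^+=(U\oplus U^*)\oplus V$, where $U$ and $U^*$ are dual isotropic subspaces of dimension $jm$. Let $Y$ act by $1$, $-1$ and $0$ on the three summands, so that $L=\mathrm{GL}(U)\times G(V)$. For $D\in\NN$ write
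$$
r_Y(D_{V^+})=\sum_\nu\mu_\nu\otimes(D_\nu)_V.
$$
Define $\rho_j\colon\NN\to\NN$ by $\rho_jD=D_\nu$, where $\nu=j^m$ consists of $m$ parts equal to $j$. Thus $\rho_0$ is the identity, and $\rho_j$ lowers the rank by $jm$, or by $2jm$ in type $\tU$. It kills all elements of smaller rank.

\begin{lemma}\label{L:rho}
\begin{enumerate}
\item The images under $\rho_j$ of the elements of degree at least $z$ span the sum of the $\NN(\lambda)$ with $z(\lambda\cup j^{2m})\geq z$.
\item We have $\rho_j\St\subset\St$, and
$$\rho_j(S_1*S_2)=\sum_{j_1+j_2=j}\rho_{j_1}S_1*\rho_{j_2}S_2.$$
\end{enumerate}
\end{lemma}

\begin{proof}
For $e\in\g(V)$ of type $\lambda$, let $e^+\in\levi$ be the sum of $e$ and an element of $\gl(U)$ of type $j^m$. In $\g(V^+)$ it has type $\lambda\cup j^{2m}$, and its forms are those of $e$ with a hyperbolic space added to $Q_j$. By Witt cancellation, the $G(V^+)$-orbit of $e^+$ determines the orbit of $e$.

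By Lemma~\ref{L:descent}(1), if $\mu_e$ occurs in $\rho_jD$ then $e^+\in\supp D$. This gives one inclusion in (1). Orbits in the boundary of an orbit have smaller dimension. So Lemma~\ref{L:descent} also shows that $\rho_j\mu_{e^+}$ is a nonzero multiple of $\mu_e$ plus terms in $\NN(V)$ of types $\lambda'$ with $z(\lambda'\cup j^{2m})>z(\lambda\cup j^{2m})$. The other inclusion follows by descending induction.

For small regular $W\in\gl(U)$ and $Z\in\g(V)$ we have
\begin{equation}\label{E:expand}
\theta_D(Y+W+Z)=\sum_\nu\theta_\nu(W)\,\theta_{D_\nu}(Z).
\end{equation}
By \eqref{E:homog}, the $\theta_\nu$ are independent on every neighbourhood of $0$. So if $D\in\St$, then $\theta_{D_\nu}(Z)$ depends only on $P_Z$, first for small $Z$ and then by \eqref{E:homog} for all $Z$. That is, $D_\nu\in\St$.

A factorization of $P_{Y+W+Z}$ consists of a factorization of $P_Z$ and one of the characteristic polynomial of $W$. The factors coming from $W$ are split, so by (b) they do not affect the signs. Substitute \eqref{E:expand} for $S_1$ and $S_2$ into \eqref{E:product} and apply \eqref{E:gl}. The result is
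$$
(S_1*S_2)_\nu=\sum_{\nu_1+\nu_2=\nu}(S_1)_{\nu_1}*(S_2)_{\nu_2}.
$$
Finally, $\nu_1+\nu_2=j^m$ holds exactly when $\nu_1=j_1^m$ and $\nu_2=j_2^m$ with $j_1+j_2=j$.
\end{proof}

Now fix also an integer $t\geq0$, and set $w(\lambda)=z(\lambda)+2mL_t(\lambda)$. By Lemma~\ref{L:comb}, $w$ is a linear function of the label, and
\begin{equation}\label{E:weight}
w(\lambda)=\max_{j\geq0}\bigl(z(\lambda\cup j^{2m})-jm(2m+1+2t)\bigr).
\end{equation}
For $v\in\mathbb Z$ let $\FF^v$ be the sum of the $\NN(\lambda)$ with $w(\lambda)\geq v$. If $D$ has a single rank and has degree $z$, define the \emph{level} of the pair $(j,D)$ to be $z-jm(2m+1+2t)$. Let $\EE^v$ be the span of the $\rho_jS$, where $S\in\St$ and $(j,S)$ has level at least $v$.

\begin{proposition}\label{P:lift}
The following hold in ranks less than $m$.
\begin{enumerate}
\item $\EE^v\subset\St\cap\FF^v$.
\item $\FF^v_\tT=\sum_{v_1+v_2=v}\EE^{v_1}_\tT*\EE^{v_2}_{\tT'}$.
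\item For each $D\in\FF^v$ there is an $E\in\EE^v$ of the same rank with $\overline E=\overline D$.
\end{enumerate}
\end{proposition}

\begin{proof}
By Lemma~\ref{L:rho}(1) and \eqref{E:weight}, $\FF^v$ is spanned by the $\rho_jD$ with $(j,D)$ of level at least $v$. Together with Lemma~\ref{L:rho}(2), this gives (1).

By Proposition~\ref{P:endo}(3), such a $D$ is a sum of products $S_1*S_2$ whose factors have ranks and degrees adding up to those of $D$. The levels of $(j_1,S_1)$ and $(j_2,S_2)$ then add up to the level of $(j_1+j_2,D)$. So Lemma~\ref{L:rho}(2) gives the inclusion $\subset$ in (2).

Conversely, consider a nonzero product $\rho_{j_1}S_1*\rho_{j_2}S_2$ of rank less than $m$. For reasons of rank, $\rho_iS_1=0$ when $i>j_1$ and $\rho_iS_2=0$ when $i>j_2$. Only one term of the sum in Lemma~\ref{L:rho}(2) survives, so the product equals $\rho_{j_1+j_2}(S_1*S_2)$. This gives the inclusion $\supset$.

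For (3), use (2) to write $D$ as a sum of products $E_1*E_2$, with $E_i\in\EE^{v_i}$ nonzero and of a single rank. If $E_2$ has positive rank, then $\overline{E_1*E_2}=0$ by (a) and \eqref{E:product}. If $E_2$ has rank zero, then $v_2\leq w(\lambda^0)=0$ by (1). In that case $E_1*E_2$ is a multiple of $E_1$, which lies in $\EE^v$. Let $E$ be the sum of the terms of this second kind.
\end{proof}

\subsection{The transfer theorem}

\begin{theorem}\label{T:transfer}
Let $k$ be any $p$-adic field.
\begin{enumerate}
\item In each type, $\St=\bigoplus_\lambda\St(\lambda)$.
\item Let $S_1\in\St_\tT(\lambda^{(1)})$ and $S_2\in\St_{\tT'}(\lambda^{(2)})$ be nonzero. Then there is a unique partition $\lambda$ of type $\tT$ with
$$\alpha(\lambda)=\alpha(\lambda^{(1)})+\alpha(\lambda^{(2)}),$$
and $S_1*S_2$ is a nonzero element of $\NN(\lambda)$.
\end{enumerate}
\end{theorem}

\begin{proof}
We prove each part by induction on the total rank $n$, taking $m>n$.

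(1) By the induction hypothesis, the part $\mathcal I$ of $R_+\St$ of rank $n$ is graded. Let $S\in\St$ have rank $n$ and degree $z$, and write $S=\sum D^\lambda$ with $D^\lambda\in\NN(\lambda)$. For each $\lambda$ and $t$, apply Proposition~\ref{P:lift}(3) to $D^\lambda$ with $v=w(\lambda)$, and keep the part of degree $z$. We get an element $E^{\lambda,t}\in\St$ of degree $z$ such that $\overline{E^{\lambda,t}}=\overline{D^\lambda}$, and which involves only types $\lambda'$ with $L_t(\lambda')\geq L_t(\lambda)$. By Proposition~\ref{P:endo}(4),
$$
S-\sum_\lambda E^{\lambda,0}\in\mathcal I,\qquad E^{\lambda,0}-E^{\lambda,t}\in\mathcal I.
$$
Let $\lambda'\neq\lambda$ have degree $z$. By Lemma~\ref{L:comb} there is a $t$ with $L_t(\lambda')<L_t(\lambda)$. The $\lambda'$-component of $E^{\lambda,t}$ is then zero, so that of $E^{\lambda,0}$ lies in $\mathcal I\subset\St$. It follows that every component of $E^{\lambda,0}$ lies in $\St$, and hence so does every component of $S$.

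(2) The product is nonzero by Proposition~\ref{P:tensor}, since $R$ is a domain. Fix $t$ and put $v_i=w(\lambda^{(i)})$. By Propositions~\ref{P:lift} and~\ref{P:endo}(4) we may write $S_i=E_i+I_i$, with $E_i\in\EE^{v_i}$ and $I_i\in R_+\St\cap\FF^{v_i}$. Then
$$
S_1*S_2=E_1*E_2+I_1*S_2+E_1*I_2.
$$
The first term lies in $\FF^{v_1+v_2}$ by Proposition~\ref{P:lift}(2).

By (1), $I_1$ is a sum of elements $y_rS'\in\FF^{v_1}$, with $S'\in\St$ of a single Jordan type. We have $(y_rS')*S_2=y_r(S'*S_2)$. By the induction hypothesis, this has the label of $y_rS'$ plus that of $S_2$. Since $w$ is linear in the label, $I_1*S_2\in\FF^{v_1+v_2}$. The same argument applies to $E_1*I_2$, after splitting $E_1$ into its components by (1).

Let $\lambda$ be a Jordan type occurring in $S_1*S_2$. We have shown that $w(\lambda)\geq v_1+v_2$, and we know that $z(\lambda)=z(\lambda^{(1)})+z(\lambda^{(2)})$. Therefore
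$$
L_t(\lambda)\geq L_t(\lambda^{(1)})+L_t(\lambda^{(2)})\qquad\text{for all }t\geq0.
$$
The sum of these inequalities over $t$ is an equality, so each of them is an equality. Lemma~\ref{L:comb}(3) now determines $\alpha(\lambda)$.
\end{proof}

\begin{example}
The zero orbit of $\mathfrak{so}_{2n}$ has label $(1,0,1,0,\dots,1,0)$. In type $\tC$ this is the label of $(2,1^{2n-2})$. So the delta distribution on any quasi-split $\mathfrak{so}_{2n}$ transfers to a combination of integrals over the minimal orbits of $\mathfrak{sp}_{2n}$.
\end{example}

For a graded subspace $\mathcal M\subset\NN$, let
$$H(\mathcal M)=\sum_\lambda\dim(\mathcal M\cap\NN(\lambda))\,x^{\alpha(\lambda)},$$
a formal power series in $x_1,x_2,\dots$. In such series we let $y_r$ stand for the monomial $x_1\cdots x_r$, or its square in type $\tU$, and we set $\Pi=\prod_r(1-y_r)$. By Theorem~\ref{T:transfer}, the bases in the proof of Proposition~\ref{P:tensor} may be chosen inside the $\St(\lambda)$, and labels add. This gives the following.

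\begin{corollary}\label{C:series}
$H(\NN_\tT)=H(\St_\tT)\,H(\St_{\tT'})\,\Pi$.
\end{corollary}

\section{The stable nilpotent distributions of unitary groups}\label{S:unitary}

Lemma~\ref{L:descent} also gives relations among the coefficients of a stable distribution. We state them for all types.

Suppose that $(V,e)=(W_j\otimes Q)\oplus(V',e')$. In type $\tU$, assume that $Q$ is a Hermitian line and put $K'=K$. In the other types, assume that $j$ is good and that $Q$ is an anisotropic plane, that is, a multiple of the norm form of a quadratic extension $K'$. For $a\in k^\times$, let $(V_a,e_a)$ be obtained by replacing $Q$ with $aQ$.

\begin{lemma}\label{L:scale}
Let $e$ have type $\lambda$, and let $c$ be the coefficient function of an element $S\in\St(\lambda)$. Then $c(e_a)=\omega_{K'}(a)^{b_j}\,c(e)$, where
$$
b_j=j\dim V+\sum_r\min(j,\lambda_r).
$$
\end{lemma}

\begin{proof}
Put $W=W_j\otimes Q$. Let $Y$ act on $W$ by a nonzero element of $K'$ of trace zero, and on $V'$ by $0$. The centralizer $L$ of $Y$ in $G(V_a)$ does not depend on $a$, and neither does $P_{Y+Z}$ for $Z\in\levi$. As $S\in\St$, the distribution $r_Y(S_{V_a})$ does not depend on $a$.

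The complement $\q$ is the orthogonal sum of a subspace of $\g(W)$ and a copy of $\Hom(V',W)$. The actions of $Y$ and $e$ on these two pieces do not depend on $a$. The form $\langle\,,\rangle$ is unchanged on the first piece and multiplied by $a$ on the second. No other orbit of type $\lambda$ has $e_a$ in its closure. So Lemma~\ref{L:descent} gives $c(e_a)\gamma(h_a)=c(e)\gamma(h)$, where $h_a$ is obtained from $h$ by multiplying its restriction to $M=[\Hom(V',W),e]$ by $a$.

Now $M$ is a vector space over $K'$, and $\ad Y$ acts on it as a scalar of trace zero which is skew-adjoint for $h$. Hence $h|_M$ is a sum of $\dim_{K'}M$ multiples of the norm form of $K'$. Multiplying one of these by $a$ multiplies its Weil index by $\omega_{K'}(a)$. Finally, if $e'$ has type $\lambda'$, then
\[
\dim_{K'}M=j\dim V'-\sum_r\min(j,\lambda'_r)\equiv b_j\pmod2.\qedhere
\]
\end{proof}

\begin{theorem}\label{T:unitary}
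In type $\tU$, over any $p$-adic field and for any $K$, the space $\St$ has a basis indexed by all partitions $\lambda$. Its elements are
$$
\sum_{e\text{ of type }\lambda}\ \Bigl(\prod_j\omega_K(\det Q_j)^{b_j}\Bigr)\mu_e.
$$
\end{theorem}

\begin{proof}
Put $\xi_r=x_1\cdots x_r$, so that $y_r=\xi_r^2$. There are two Hermitian forms of each positive dimension, so $H(\NN_\tU)=\prod_r(1+\xi_r)/(1-\xi_r)$. By Corollary~\ref{C:series}, $H(\St_\tU)^2=\prod_r(1-\xi_r)^{-2}$. Thus $\dim\St(\lambda)=1$ for every $\lambda$. Lemma~\ref{L:scale} determines the coefficients up to a common factor.
\end{proof}

\section{The stable nilpotent distributions of symplectic and orthogonal groups}\label{S:sp}

\subsection{Packets of rational orbits}
In this section the type is $\tB$, $\tC$ or $\tD$, and congruences are modulo $2$. A partition $\lambda$ is \emph{special} if each of its pairs ends in a row $r\equiv\dim V$. This agrees with the usual definition \cite[\S6.3]{CM}. Set
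$$
J(\lambda)=\{r\colon r\equiv\dim V,\ \lambda_r\text{ is good},\ \lambda_r>\lambda_{r+1}\}.
$$
These are the rows that describe Lusztig's canonical quotient; see \cite{Sommers}. For $e$ of type $\lambda$ and $r\in J(\lambda)$ put
$$
d_r(e)=\prod_{j\geq\lambda_r,\ j\text{ good}}\det Q_j\ \in k^\times/k^{\times2}.
$$

\begin{definition}
A \emph{packet} is a nonempty set consisting of all classes $(V,e)$ with a given special Jordan type $\lambda$ and given values of the $d_r(e)$, $r\in J(\lambda)$.
\end{definition}

The number of packets of type $\lambda$ is $\kappa^{f(\lambda)}$, where $f(\lambda)=|J(\lambda)|$ in types $\tC$ and $\tD$. In type $\tB$ we have $f(\lambda)=|J(\lambda)|-1$, because the last good row lies in $J(\lambda)$ and its invariant is fixed by $\det V$.

\subsection{Counting stable distributions}

\begin{proposition}\label{P:count}
If $\lambda$ is special then $\dim\St(\lambda)=\kappa^{f(\lambda)}$. Otherwise $\St(\lambda)=0$.
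\end{proposition}

\begin{proof}
Let $\Sigma_\tT=\sum\kappa^{f(\lambda)}x^{\alpha(\lambda)}$, summed over the special partitions of type $\tT$. We shall prove that
\begin{equation}\label{E:goal}
H(\NN_\tT)\,\Pi=(\Sigma_\tT\Pi)(\Sigma_{\tT'}\Pi).
\end{equation}
All these series have constant term $1$. So \eqref{E:goal} and Corollary~\ref{C:series} give $H(\St_\tT)=\Sigma_\tT$, first in types $\tB$ and $\tD$ and then in type $\tC$.

\emph{Coordinates.} Put $g_r=\alpha_r-\alpha_{r+1}$ and $\bar g_r=\frac12(\bar\lambda_r-\bar\lambda_{r+1})$, so that $x^\alpha=\prod y_r^{g_r}$. Let $\eta=1$ in type $\tD$ and $\eta=0$ otherwise. In type $\tC$ we have $\bar g=g$. In types $\tB$ and $\tD$ we have $\bar g_r=g_r-1$ for $r\equiv\eta$ and $\bar g_r=g_r+1$ for $r\not\equiv\eta$.

Note that $\bar g_r=-1$ if $(r,r+1)$ is a pair, $\bar g_r=0$ if $\lambda_r=\lambda_{r+1}$ is good, and $\bar g_r>0$ otherwise. It follows that the partitions of a given type correspond to the finitely supported integer sequences $g$ with $\bar g_r\geq-1$ and $\bar g_r+\bar g_{r+1}\geq0$ for all $r$. In all three types, the special ones are those with
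$$
g_r\geq0\ \ (r\equiv\eta),\qquad g_r\geq-1\ \ (r\not\equiv\eta),\qquad g_r+g_{r+1}\geq0.
$$
For special partitions we have
\begin{equation}\label{E:f}
f(\lambda)=\#\{r\equiv\eta\colon g_r>0\}-\#\{r\not\equiv\eta\colon g_r=-1\}.
\end{equation}
Indeed, in type $\tC$ the first term counts $J(\lambda)$ together with the last rows of the pairs, and the second counts the pairs. In types $\tB$ and $\tD$, each couple of rows $(r,r+1)$ with $r\equiv\eta$ is either a pair or consists of good entries. So the first term counts the good rows $r\equiv\dim V$, omitting the first row in type $\tB$. The second counts the good rows $r\equiv\dim V$ which are not in $J(\lambda)$.

It suffices to prove \eqref{E:goal} after setting $x_r=0$ for $r>N$, for arbitrarily large $N$ with $N\equiv\eta$. This restricts all sums to the sequences with $g_r=0$ for $r>N$. From now on products run over $r\leq N$. Put
$$
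u_r=\frac{1-y_r}{\kappa y_r},\qquad C_s=\sum_I\prod_{r\in I}u_r,
$$
where $I$ runs over the \emph{sparse} subsets of $\{1,\dots,s\}$, meaning those without two consecutive elements.

\emph{Special partitions.} Sort these by the set $I$ of all $r\leq N$ such that either $r\equiv\eta$ and $g_r=0$, or $r\not\equiv\eta$ and $g_r=-1$. The condition $g_r+g_{r+1}\geq0$ says that $I$ is sparse, and that $N\notin I$ if $N\not\equiv\eta$. Sum over the remaining choices, using \eqref{E:f}, and multiply by $\Pi$. An index $r\equiv\eta$ then contributes $\kappa y_ru_r$ if $r\in I$ and $\kappa y_r$ if not. Any other index contributes $u_r$ if $r\in I$ and $1$ if not. So for $N$ of either parity,
\begin{equation}\label{E:sigma}
\Sigma_\tT\Pi=C_{N'}\prod_{r\equiv\eta}\kappa y_r,\qquad\text{where }N'\in\{N-1,N\},\ N'\equiv\eta.
\end{equation}

\emph{Rational orbits.} Let $\Xi$ be the sum over all partitions of $\prod u_ry_r^{\bar g_r}$, weighted by the number of choices of the forms $Q_j$. Here we ignore the determinant condition in type $\tB$. Sort the partitions by the set $Z=\{r\leq N\colon\bar g_r\leq0\}$. An index $r\notin Z$ contributes $u_r\sum_{i>0}y_r^i=\kappa^{-1}$. An index $r\in Z$ contributes $u_r$ if $\bar g_r=0$, and $u_r/y_r=u_r+\kappa u_r^2$ if $\bar g_r=-1$.

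Cut the rows into blocks after each $r$ with $\bar g_r>0$. A block is either a pair or a maximal run of equal good entries. Assign each factor $\kappa^{-1}$ to the block ending at that index. By \eqref{E:forms}, a block with one row contributes $1$, and a block with two rows $r,r+1$ contributes
$$
\kappa^{-1}\bigl((2\kappa-1)u_r+u_r+\kappa u_r^2\bigr)=2u_r+u_r^2.
$$
A longer block contributes $2\prod u_r$, taken over its rows other than the last. Thus a maximal interval of $Z$ contributes $2u_r+u_r^2$ if it is a single point $r$, and $2\prod u_r$ if it is longer. This is exactly the total weight of the ways of writing that interval as the union of an ordered pair of sparse sets.

It remains to treat the block containing row $N+1$. In type $\tC$ it consists of zeros and carries no form. The corresponding interval of $Z$, if nonempty, ends at $N$ and contributes just $\prod u_r$. This is the weight obtained by forbidding $N$ in the second sparse set. So $\Xi=C_NC_{N-1}$, and
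$$
H(\NN_\tC)\,\Pi=C_NC_{N-1}\prod_r\kappa y_r.
$$
In types $\tB$ and $\tD$ we have $\bar g_{N+1}=1$, since $N\equiv\eta$. So this block ends at row $N+1$ and behaves like the others, except that it lacks the factor $\kappa^{-1}$. Thus $\Xi=\kappa C_N^2$. Passing from $\bar g$ to $g$, and dividing by $\kappa$ in type $\tB$ to fix the determinant, we obtain
$$
H(\NN_\tT)\,\Pi=\kappa^{N+\eta}C_N^2\prod_{r\equiv\eta}y_r^2
=\Bigl(C_N\prod_{r\equiv\eta}\kappa y_r\Bigr)^2.
$$
In each case \eqref{E:goal} follows from \eqref{E:sigma}.
\end{proof}

\subsection{The classification}

\begin{theorem}\label{T:stable}
In types $\tB$, $\tC$ and $\tD$, over any $p$-adic field, the sums $\sum_{e\in\mathcal P}\mu_e$, where $\mathcal P$ runs over the packets, form a basis of $\St$.
\end{theorem}

\begin{proof}
By Theorem~\ref{T:transfer}(1) and Proposition~\ref{P:count}, it suffices to show that for special $\lambda$ the coefficient function $c$ of any element of $\St(\lambda)$ is constant on packets. We use induction on the rank, and distinguish two cases.

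Suppose first that every $r$ with $\lambda_r$ good and $\lambda_r>\lambda_{r+1}$ lies in $J(\lambda)$. Then a packet fixes all the determinants $\det Q_j$. We must show that $c$ is unchanged when one quadratic form $Q_j$ is replaced by a different form $Q_j'$ of the same dimension and determinant. Two forms of dimension at least $3$ represent a common nonzero value, because their difference is isotropic. Splitting off common lines, we reach two distinct planes of the same determinant. These have the form $Q$ and $aQ$, with $Q$ anisotropic.

By Lemma~\ref{L:scale} it is now enough that $b_j$ be even. In type $\tC$, $j$ is even and $b_j\equiv\sum_r\min(j,\lambda_r)$. In types $\tB$ and $\tD$, $j$ is odd and $b_j\equiv\sum_r\max(\lambda_r-j,0)$. In both sums only bad parts can give odd terms, and bad parts come in pairs.

Suppose now that $j=\lambda_r>\lambda_{r+1}$ is good and $r\not\equiv\dim V$. As $\lambda$ is special, no pair starts in row $r+1$, so $\lambda_{r+1}$ is good as well. Subtracting $2$ from each of the first $r$ rows therefore gives a special partition $\lambda^-$, and $J(\lambda^-)=J(\lambda)$. The map $y_r$ is injective on $\St$ by Proposition~\ref{P:tensor}, so Proposition~\ref{P:count} gives $\St(\lambda)=y_r\St(\lambda^-)$.

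We compute $y_r$ by \eqref{E:indcoef}. Let $e$ have type $\lambda$, and let $U\subset\ker e$ be isotropic of dimension $r$, with $e^-=e|_{U^\perp/U}$ of type $\lambda^-$. Since $e$ kills both $U$ and $V/U^\perp$, each row loses at most one box in passing from $V$ to $V/U$, and at most one more in passing to $U^\perp/U$. So each of the first $r$ rows loses a box at the first step. The rank of $e^{j-1}$ thus drops by $r$, which means that $U\subset e^{j-1}V$. By dimension, $U=\ker e\cap e^{j-1}V$.

Conversely, for this $U$ the passage to $U^\perp/U$ replaces $W_i\otimes Q_i$ by $W_{i-2}\otimes a_iQ_i$ for each $i\geq j$, where $a_i$ depends only on $i$. The other summands are unchanged. Hence the coefficient of $\mu_e$ in $y_rS$ equals the coefficient of $\mu_{e^-}$ in $S$. Moreover, for $s\in J(\lambda)$ the ratio $d_s(e^-)/d_s(e)$ depends only on $\lambda$, $r$ and $s$. The induction hypothesis completes the proof.
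\end{proof}

By Proposition~\ref{P:endo}(1), the stable elements of $\NN(V)$ for a quasi-split $\g(V)$ are obtained by keeping, in Theorems~\ref{T:unitary} and~\ref{T:stable}, the orbits that lie in $\g(V)$.

\begin{remark}\label{R:SO}
An $\mathrm O(V)$-orbit with an odd part is a single $\mathrm{SO}(V)$-orbit. Any other one, for $V\neq0$, is the union of two $\mathrm{SO}(V)$-orbits. The integral over each of these is induced from the zero orbit of a product of general linear algebras, and so is stable. Thus for $\mathrm{SO}_{2n}$ one need only split each such packet in two.
\end{remark}

\begin{example}
Table~\ref{Tab:sp6} gives the result for $\mathrm{Sp}_6$. Here $\kappa=4$ if $p$ is odd, and $\kappa=2^{[k:\mathbb Q_2]+2}$ if $p=2$. The packets of type $[4,2]$ are indexed by $\det Q_4\det Q_2$, and those of type $[2^2,1^2]$ by $\det Q_2$.
\begin{table}[ht]
\begin{tabular}{|cccc|}
\hline Partition & Label & \# Rational orbits & $\dim\St(\lambda)$\\ \hline
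$[6]$ & $(3)$ & $\kappa$ & $1$\\
$[4,2]$ & $(2,1)$ & $\kappa^2$ & $\kappa$\\
$[4,1^2]$ & $(2,0,1)$ & $\kappa$ & $0$\\
$[3^2]$ & $(1,2)$ & $1$ & $1$\\
$[2^3]$ & $(1,1,1)$ & $2\kappa$ & $1$\\
$[2^2,1^2]$ & $(1,1,0,1)$ & $2\kappa-1$ & $\kappa$\\
$[2,1^4]$ & $(1,0,1,0,1)$ & $\kappa$ & $0$\\
$[1^6]$ & $(0,1,0,1,0,1)$ & $1$ & $1$\\ \hline
\end{tabular}
\caption{Stable nilpotent distributions on $\mathfrak{sp}_6(k)$.}\label{Tab:sp6}
\end{table}
\end{example}

Let $\Gamma^{\mathrm{st}}_e(X)$ be the sum of the Shalika germs $\Gamma_e(X')$ over the rational classes $X'$ in the stable class of $X$.

\begin{corollary}
For $\mathrm{Sp}_{2n}$ and split $\mathrm{SO}_{2n+1}$, the germ $\Gamma_e^{\mathrm{st}}$ vanishes identically if and only if $e$ is not special. For special $e$ it depends only on the packet of $e$, and the germs of distinct packets are linearly independent.
\end{corollary}

\begin{proof}
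The distributions $\sum_e\Gamma_e^{\mathrm{st}}(X)\mu_e$ are stable. They span the stable nilpotent distributions, since a function that they all kill has vanishing stable orbital integrals near $0$. Now apply Theorem~\ref{T:stable}.
\end{proof}

\section{Some remarks on nonstandard transfer and other groups}\label{S:remarks}

Twisted endoscopy leads to one more comparison, the nonstandard transfer between $\mathfrak{sp}_{2n}$ and $\mathfrak{so}_{2n+1}$. It exists and commutes with the Fourier transform up to a constant, by \cite[\S1.8]{W08} and \cite{Ngo}. In our notation, there is an isomorphism $\St_\tB\to\St_\tC$ which preserves the function $\theta_S(P)$. Atobe and Ciubotaru \cite{AC} take as a hypothesis, even for large $p$, that the corresponding twisted transfer respects geometric orbits. On the Lie algebra this follows from our method.

\begin{proposition}
The isomorphism $\St_\tB\to\St_\tC$ preserves labels.
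\end{proposition}

\begin{proof}
It preserves rank and degree, and it commutes with the $y_r$ and the $\rho_j$ by \eqref{E:indtheta} and \eqref{E:expand}. So it preserves the spaces $\EE^v$. Given $S\in\St_\tB(\lambda)$ and $t\geq0$, put $v=w(\lambda)$ and write $S=E+I$ with $E\in\EE^v$ and $I\in R_+\St\cap\FF^v$. The image of $E$ lies in $\FF^v$, and so does that of $I$, by induction on the rank. Thus $L_t(\lambda')\geq L_t(\lambda)$ for every $t$ and every type $\lambda'$ occurring in the image of $S$. As in the proof of Theorem~\ref{T:transfer}, this forces $\alpha(\lambda')=\alpha(\lambda)$.
\end{proof}

Two questions are not answered here. First, Theorem~\ref{T:transfer} finds the geometric orbit that carries a transfer, but gives no closed formula for the coefficients of the individual rational orbits. Such a formula is given in \cite{W01} in the range treated there. Secondly, we have not considered spin groups, quaternionic forms or exceptional groups. Our argument places a group inside a Levi subgroup of groups of arbitrarily large rank, so the exceptional groups in small residual characteristic will need a different idea.

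\end{document}
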